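\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fA}{\mathfrak A}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Landau's problem up to a small cofactor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the Riemann hypothesis for Hecke $L$-functions. We show that for every $\eps>0$ there is a fixed polynomial $n^2+h^2$, with $h\ll 1/\eps$, which has a prime factor larger than $n^{2-\eps}$ for infinitely many $n$, and that almost all $h$ have this property. The same holds for $n^2+Dh^2$ for every $D\ge1$. More generally, for almost all $h$ the sizes of the large prime factors may be prescribed.
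\end{abstract}
\maketitle

\section{Introduction}

No polynomial in one variable of degree at least two is known to take infinitely many prime values. The case of $n^2+1$ is one of Landau's problems. Say that a sequence has exponential density $\theta$ if it has $x^{\theta+o(1)}$ terms up to $x$, so that Landau's sequence has density $1/2$. Friedlander and Iwaniec \cite{FI} found primes in the sequence $a^2+b^4$, of density $3/4$, and Heath-Brown \cite{HB} in the sequence $a^3+2b^3$, of density $2/3$. By taking $b$ small in the latter, X.~Li \cite{Li} reached every density above $43/67$. These works rest on bilinear estimates, in which both factors must be smaller than $x^\theta$. At $\theta=1/2$ no range of this kind is left.

Landau's problem has therefore been weakened in two ways. In the first, the polynomial is kept fixed and one asks for $P^+(n^2+1)>n^{\vartheta}$ infinitely often, where $P^+$ is the largest prime factor. Hooley \cite{Ho} obtained $\vartheta=1.1$, and Deshouillers and Iwaniec \cite{DI} obtained $1.2024$. After further work of de la Bret\`eche and Drappeau, Merikoski, and Pascadi, the exponent $1.312$ was reached by Grimmelt and Merikoski \cite{GM}, and R.~Li \cite{RLi} refined this to $1.317$. To our knowledge, no exponent close to $2$ has been deduced from the Riemann hypothesis for any fixed irreducible quadratic.

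In the second, one insists on primes and lets the polynomial vary with $n$. Harman and Lewis \cite{HL} found infinitely many primes $p=n^2+h^2$ with $h<p^{0.119}$; see also \cite{GMPP} for $n^2+h$ on average over $h$. Under the Riemann hypothesis for Hecke $L$-functions, Ankeny \cite{An} showed in 1952 that one may take $h\ll\log p$. This says nothing about any single polynomial. Recently Gou, Wang and Xu \cite{GWX} have treated prime values of $n^2+1$ itself, assuming in addition a hypothesis on ratios of $L$-functions.

We show that the Riemann hypothesis alone gives the exponent $2-\eps$ for fixed polynomials. By GRH we mean that the nontrivial zeros of the $L$-functions of unitary Hecke characters of imaginary quadratic fields have real part $1/2$. Characters of infinite order are included. For a given $D$, only the field $\mathbb Q(\sqrt{-D})$ is used.

\begin{thm}\label{thm:1}
Assume GRH. There is an absolute constant $C$ with the following property. Let $D\ge1$ be an integer, let $0<\eps<1$, and let $\mathcal H$ be the set of integers $h\geq 1$ such that
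\[
P^+(n^2+Dh^2)>n^{2-\eps}\quad\text{for infinitely many } n .
\]
\begin{enumerate}
\item[(i)] The set $\mathcal H$ contains an integer $h\le C/\eps$.
\item[(ii)] If $h$ is divisible by all positive integers up to $C/\eps$, then for every sufficiently large $x$ there is a positive integer $n\le x$ with $P^+(n^2+Dh^2)>x^{2-\eps}$.
\item[(iii)] The set $\mathcal H$ has natural density $1$.
\end{enumerate}
\end{thm}

The exponent $2$ is of course best possible. Since $C$ does not depend on $D$, applying (i) to each squarefree $D$ shows that the exponent $2-\eps$ holds for a proportion $\gg\eps^2$ of all the polynomials $n^2+d$ with $d\ge 1$. Part (iii) is contained in the case $r=1$ of the next result.

\begin{thm}\label{thm:2}
Assume GRH. Let $D\ge1$ be an integer, let $\eps>0$, and let $\alpha_1,\dots,\alpha_r$ be positive numbers with sum $2$. For all $h$ outside a set of natural density zero, there are arbitrarily large $x$ such that at least $x(\log x)^{-2/5}$ positive integers $n\le x$ satisfy
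\[
n^2+Dh^2=m\,p_1\cdots p_r,\qquad m\le n^{\eps},\qquad n^{\alpha_j-\eps}<p_j<n^{\alpha_j+\eps},
\]
for some integer $m$ and primes $p_1,\dots,p_r$.
\end{thm}

These theorems fall short of Landau's problem in three respects. They are conditional, the cofactor $m$ is not removed, and the admissible $h$ depend on $\eps$, so that $h=1$ is not covered.

Our starting point is a device of Soundararajan \cite{So}. He showed on the Riemann hypothesis that $[x,x+C_\eps\sqrt x]$ contains an $x^\eps$-smooth number, by counting integers with a weight $a*a*\Lambda$. The Dirichlet polynomial of $a$ then appears squared at the zeros, where its mean square can be bounded without loss. In his work $a$ is long and the prime is small. We reverse these proportions and work in Ankeny's family of characters. If $a$ has length $M$, the main term grows by a factor $\log^2M$ and the error term only by $\log M$. When $M$ is a small power of $n$, this cancels Ankeny's logarithm.

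Two further points arise. First, our characters are trivial on the rational integers, and the resulting diagonal terms could cost the whole gain. We avoid them by supporting $a$ on primitive ideals, and by showing that multiplication by a short sum over primes is a bounded operator on such coefficients. Second, the analytic argument gives only a positive proportion of $h$. We obtain the same proportion among the $h$ coprime to any given modulus, and pass to almost all $h$ through sets of multiples.

\section{Notation and outline of the proof}\label{sec:outline}

Since $(fn)^2+Df^2h^2=f^2(n^2+Dh^2)$, it suffices to prove both theorems for squarefree $D$, with the little room in the exponents that our proofs provide. Let $K=\mathbb Q(\sqrt{-D})$. Ideals are ideals of its ring of integers, $N$ is the norm, and $\tau$ counts divisors of ideals or of rational integers. Put
\[
\chi=\Big(\frac{-4D}{\cdot}\Big),\qquad \ell=L(1,\chi),\qquad g(q)=q\prod_{p\mid q}\Big(1-\frac{\chi(p)}p\Big).
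\]
We write $\hat f(u)=\int_\R f(x)e^{iux}\,dx$.

Fix a squarefree integer $Q\geq 1$ and real numbers $H\ge1$ and $0<\delta\le 1/4$. Throughout, $X$ is sufficiently large in terms of all the other parameters, and
\[
L=\log X,\qquad M=X^\delta,\qquad T=\frac{X}{H\sqrt D}.
\]
In particular $X^{1/2}\le T\le X$. Implied constants do not depend on $D$, $Q$, $H$ or $\delta$ unless we say so.

\subsection{The weights}
Let $\cP$ be the set of split prime ideals not dividing $2Q$. Let $\cS$ be the set of integral ideals that are prime to $2Q$ and divisible by no rational prime. Let $a$ be the indicator function of $\{\fm\in\cS:N\fm\le M\}$. The series
\[
\sum_{\fm\in\cS}N\fm^{-s}=\prod_{p\nmid 2Q}\frac{1+p^{-s}}{1-\chi(p)p^{-s}}
\]
has a simple pole at $s=1$ with residue $4\ell\Pi/\pi^2$, where $\Pi=\prod_{p\mid Q,\,p>2}\frac{p-\chi(p)}{p+1}$. By the Hardy--Littlewood Tauberian theorem,
\begin{equation}\label{eq:A}
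\fA:=\sum_{\fm}\frac{a(\fm)}{N\fm}\sim\frac{4\ell\,\Pi}{\pi^2}\,\delta L\qquad (X\to\infty).
\end{equation}

For a real smooth function $V$ supported in $[-3,3]$, let $\lambda_V$ be the function supported on $\cP$ given by
\[
\lambda_V(\fp)=\frac{\log N\fp}{L}\,V\Big(\frac{\log N\fp}{L}\Big).
\]
Given smooth functions $V_1,\dots,V_r$ with values in $[0,1]$ and compact support in $(0,3]$, we use the Dirichlet convolution
\[
w=a*a*\lambda_{V_1}*\cdots*\lambda_{V_r}.
\]
Fix once and for all a smooth $\Phi\ge0$ supported in $[1,2]$ with $\int\Phi=1$. Taking arguments in $(-\pi,\pi]$, define
\[
R(h)=\sum_{\substack{z=n+h\sqrt{-D}\\ n\in\Z}}w((z))\,\Phi\Big(\frac{|z|^2}{X^2}\Big)\Phi(T\arg z),
\qquad
\Sigma=\sum_{\fa}w(\fa)\Phi\Big(\frac{N\fa}{X^2}\Big).
\]
Every nonzero term of $R(h)$ satisfies
\begin{equation}\label{eq:support}
1\le h\le 3H,\qquad X/2\le n\le 2X .
\end{equation}

\subsection{The main propositions}
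The theorems follow from an asymptotic formula for $R(h)$ on average over a bounded range, together with an upper bound for individual $h$.

\begin{prop}\label{prop:main}
Assume GRH. For every $q\mid Q$,
\[
\sum_{h\equiv0\bmod q}R(h)=\frac{H\,\Sigma}{2\ell\, g(q)X}+O(X\fA).
\]
The implied constant depends only on $V_1,\dots,V_r$.
\end{prop}

\begin{prop}\label{prop:sieve}
Let $1\le h\le 3H$ and $1\le\kappa\le2$. Let $S(\fm,h)$ be the number of integers $n\in[X/2,2X]$ such that $(n+h\sqrt{-D})=\fm\fv$, where $\fv$ is an integral ideal with no prime factor of norm below $X^\delta$. Then
\[
\sum_{\substack{N\fm\le M^2\\ (\fm,2Q)=1}}\tau(\fm)^\kappa S(\fm,h)\ll_{D,\delta}\rho(h)\,\frac XL\,(\Pi L)^{2^\kappa},
\qquad \rho(h)=\prod_{p\mid h}\Big(1+\frac{C_0}p\Big),
\]
where $C_0$ is an absolute constant.
\end{prop}

We prove Proposition \ref{prop:sieve} in Section \ref{sec:sieve}, Proposition \ref{prop:main} in Sections \ref{sec:mean} and \ref{sec:main}, and Theorem \ref{thm:2} in Section \ref{sec:almost}. The first two parts of Theorem \ref{thm:1} can be deduced at once. We use the Prime Ideal Theorem in the form
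\begin{equation}\label{eq:PIT}
\sum_{\fp\in\cP}(\log N\fp)\,\Phi(N\fp/Z)\sim Z\qquad(Z\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1} (i) and (ii)]
Take $Q=1$, $r=1$ and $\delta=\eps/4$. Let $V_1$ be a fixed function supported in $[1/2,3]$ and equal to $1$ on $[1,5/2]$. Applying \eqref{eq:PIT} with $Z=X^2/N(\fm_1\fm_2)\ge X^{3/2}$, for $\fm_1,\fm_2$ in the support of $a$, gives $\Sigma\sim X^2\fA^2/L$. By \eqref{eq:A} and Proposition \ref{prop:main},
\[
\sum_hR(h)=\Big(\frac{\eps H}{2\pi^2}+O(1)\Big)X\fA ,
\]
with an absolute implied constant. Note that $\ell$ has cancelled. The right side is positive for $H=C/(3\eps)$ if $C$ is a large absolute constant. By \eqref{eq:support}, for every large $X$ there are therefore $1\le h\le C/\eps$ and $n\in[X/2,2X]$ with
\[
P^+(n^2+Dh^2)\ge X^2/M^2=X^{2-\eps/2}.
\]
Some $h$ occurs for arbitrarily large $X$, which proves (i). Now let $h_0$ be divisible by all integers up to $C/\eps$, and take $X=x/(2h_0)$. Multiplying $n$ and $h$ by $h_0/h$ proves (ii) for $h_0$.
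\end{proof}

\section{Sieve bounds}\label{sec:sieve}

Here we prove Proposition \ref{prop:sieve}. Implied constants may depend on $D$ and $\delta$. Write $\fm=c\,\fm_0$ with $c$ an odd positive integer and $\fm_0\in\cS$. Then $\fm\cap\Z=d\Z$, where $d=cN\fm_0\le X^{1/2}$. If $\fm$ divides $n+h\sqrt{-D}$, then $c\mid h$ and $n$ lies in a single class modulo $d$.

Let $p<X^\delta$ be a prime with $\chi(p)=1$ and $p\nmid hd$. An integer $n$ counted by $S(\fm,h)$ has $p\nmid n^2+Dh^2$, so it avoids two classes modulo $p$. Brun's upper bound sieve \cite[Theorem 2.2]{HR} gives
\[
S(\fm,h)\ll\frac Xd\prod_{\substack{p<X^\delta,\ p\nmid hd\\ \chi(p)=1}}\Big(1-\frac2p\Big)
\ll\frac{X}{L}\,\frac{\beta(h)\beta(N\fm_0)}{cN\fm_0},
\qquad \beta(k)=\prod_{\substack{p\mid k\\ p>2}}\Big(1-\frac2p\Big)^{-1}.
\]
Since $\tau(\fm)\le\tau(c)^2\tau(\fm_0)$, the sum in the proposition is
\[
\ll\frac XL\cdot\beta(h)\sum_{c\mid h}\frac{\tau(c)^4}{c}\cdot
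\sum_{\substack{\fm_0\in\cS\\ N\fm_0\le X}}\frac{\tau(\fm_0)^\kappa\beta(N\fm_0)}{N\fm_0}.
\]
The middle factor is at most $\rho(h)$ if $C_0$ is large. By Mertens' estimates, the last factor is at most
\[
\prod_{\substack{p\le X\\ p\nmid 2Q}}\Big(1+\frac{2^\kappa(1+\chi(p))}{p}+O\Big(\frac1{p^2}\Big)\Big)\ll(\Pi L)^{2^\kappa}.
\]
This proves the proposition.

\section{Mean values of Dirichlet polynomials}\label{sec:mean}

This section does not use GRH.

\subsection{The characters}
Fix $q\mid Q$. The order $\cO_q=\Z[q\sqrt{-D}]$ has discriminant $-4Dq^2$ and conductor dividing $2q$. Let $u_q\in\{2,4\}$ be its number of units. Let $I$ be the group of fractional ideals prime to $2Q$, and let $I_q$ be the subgroup generated by the ideals $(z)\in I$ with $z\in\cO_q$.

We recall the following facts \cite[\S7]{Cox}. An integral ideal in $I$ lies in $I_q$ if and only if it has a generator in $\cO_q$, and this generator is unique up to units of $\cO_q$. The quotient $I/I_q$ is the class group of $\cO_q$. Its order $c_q$ is given by Dirichlet's class number formula
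\begin{equation}\label{eq:cnf}
\frac{2\pi c_q}{u_q}=2\sqrt D\,\ell\,g(q).
\end{equation}

For each integer $k$ divisible by $u_q$, the rule $(z)\mapsto(z/|z|)^k$ for $z\in\cO_q$ defines a character of $I_q$. It has $c_q$ extensions to $I$. Let $\Psi_q$ be the set of all these extensions, and write $k=k_\psi$. They are unitary Hecke characters, and they satisfy
\begin{equation}\label{eq:rational}
\psi(\fp)\psi(\bar\fp)=1\qquad(\fp\in\cP).
\end{equation}

\begin{lem}\label{lem:large}
Let $Y\ge1$, and let $b$ be supported on the $\fn\in\cS$ with $N\fn\le Y$. Then
\[
\sum_{\substack{\psi\in\Psi_q\\ |k_\psi|\le Y}}\Big|\sum_\fn b(\fn)\psi(\fn)\Big|^2\ll c_qY\sum_\fn|b(\fn)|^2 .
\]
\end{lem}

\begin{proof}
In each class $\mathcal C$ of $I/I_q$ fix an integral ideal $\fn_{\mathcal C}$. For integral $\fn\in\mathcal C$, let $\theta_\fn$ be the argument of a generator in $\cO_q$ of $\fn\bar\fn_{\mathcal C}$. By orthogonality on $I/I_q$, the left side equals
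\[
c_q\sum_{\mathcal C}\ \sum_{\substack{|k|\le Y\\ u_q\mid k}}\Big|\sum_{\fn\in\mathcal C}b(\fn)e^{ik\theta_\fn}\Big|^2 .
\]
Let $\fn\ne\fn'$ lie in $\mathcal C$ and in the support of $b$. The numbers congruent to $\theta_\fn-\theta_{\fn'}$ modulo $2\pi/u_q$ are the arguments of the generators $z\in\cO_q$ of $\fn\bar\fn'$. No such $z$ is rational, because distinct elements of $\cS$ are not rational multiples of each other. Thus $|\operatorname{Im}z|\ge1$, while $|z|\le Y$. Within each class the points $\theta_\fn$ are therefore $1/Y$-spaced modulo $2\pi/u_q$. The dual form of the large sieve inequality \cite[Theorem 7.7]{IK} bounds the sum over $k$ by $O(Y\sum_{\fn\in\mathcal C}|b(\fn)|^2)$.
\end{proof}

\subsection{Twisting by short sums over primes}
For real $t$ put
\[
A(t,\psi)=\sum_\fm\frac{a(\fm)\psi(\fm)}{N\fm^{1/2+it}},\qquad
P_V(t,\psi)=\sum_{\fp}\frac{\lambda_V(\fp)\psi(\fp)}{N\fp^{1/2+it}} .
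\]
Fix a smooth even function $U\ge0$, supported in $[-\frac1{4r},\frac1{4r}]$, such that
\begin{equation}\label{eq:U}
\hat U\ge0\ \text{ on }\R,\qquad \hat U\ge1\ \text{ on }[-1,1].
\end{equation}
One may take a large multiple of $f*f$, where $f\ge0$ is an even bump function supported in $[-\frac1{8r},\frac1{8r}]$.

\begin{lem}\label{lem:twist}
For $Y\ge X^{1/2}$, real $t$ and $t'$, and integers $0\le j\le r$,
\[
\sum_{\substack{\psi\in\Psi_q\\ |k_\psi|\le Y}}|A(t,\psi)|^2\,|P_U(t',\psi)|^{2j}\ll_r c_qY\fA .
\]
\end{lem}

\begin{proof}
For $\fn\in\cS$ and $\fp\in\cP$, set $\fn\circ\fp=\fn/\bar\fp$ if $\bar\fp\mid\fn$, and $\fn\circ\fp=\fn\fp$ otherwise. Then $\fn\circ\fp\in\cS$ and $(\fn\circ\fp)\circ\bar\fp=\fn$. By \eqref{eq:rational} we have $\psi(\fn\circ\fp)=\psi(\fn)\psi(\fp)$.

Put $\nu(\fp)=\lambda_U(\fp)N\fp^{-1/2}$, so that $\nu(\bar\fp)=\nu(\fp)\ge 0$. For $\fn\in\cS$ with $N\fn\le X$,
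\begin{equation}\label{eq:schur}
\sum_\fp\nu(\fp)\Big(\frac{N\fn}{N(\fn\circ\fp)}\Big)^{1/2}
\le\sum_{\bar\fp\mid\fn}\lambda_U(\fp)+\sum_\fp\frac{\lambda_U(\fp)}{N\fp}
\ll_r\frac{\log N\fn}{L}+\frac1L\sum_{p\le X}\frac{\log p}p\ll1 .
\end{equation}

Suppose that $b$ is supported on the $\fn\in\cS$ with $N\fn\le Z$, where $Z\le X^{1/2}$. Then
\[
P_U(t',\psi)\sum_\fn b(\fn)\psi(\fn)=\sum_{\fn\in\cS}b'(\fn)\psi(\fn),
\qquad b'(\fn)=\sum_\fp\nu(\fp)N\fp^{-it'}\,b(\fn\circ\fp).
\]
The coefficients $b'$ do not depend on $\psi$, and are supported on $N\fn\le ZX^{1/(4r)}$. By Cauchy's inequality and \eqref{eq:schur},
\[
|b'(\fn)|^2\ll_r\sum_\fp\nu(\fp)\Big(\frac{N(\fn\circ\fp)}{N\fn}\Big)^{1/2}|b(\fn\circ\fp)|^2 .
\]
We sum over $\fn$, substitute $\fn=\fm\circ\bar\fp$, and apply \eqref{eq:schur} to $\fm$. This gives $\sum|b'(\fn)|^2\ll_r\sum|b(\fm)|^2$.

Start from $b(\fm)=a(\fm)N\fm^{-1/2-it}$, for which $\sum|b(\fm)|^2=\fA$, and repeat this step $j$ times. We find that $A(t,\psi)P_U(t',\psi)^j$ is a sum over $\fn\in\cS$ with $N\fn\le X^{1/2}$, and that the squared moduli of its coefficients have sum $O_r(\fA)$. Now apply Lemma \ref{lem:large}.
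\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:main}

In this section implied constants may depend on $V_1,\dots,V_r$.

\subsection{Long sums over primes}
The polynomials $P_{V_j}$ may be far too long for Lemma \ref{lem:large}. We use GRH, here and nowhere else, to bound them by the short polynomial $P_U$. Write
\[
\cL(t,\psi)=1+\frac{\log(2+|k_\psi|+|t|)}{L}.
\]

\begin{lem}\label{lem:zeros}
Assume GRH, and let $\psi\in\Psi_q$ be nontrivial. For all real $t$,
\[
\prod_{j=1}^r|P_{V_j}(t,\psi)|\ll\cL(t,\psi)^r+\sum_{l\in\Z}\frac{|P_U(t+l/L,\psi)|^{2r}}{1+l^2}.
\]
\end{lem}

\begin{proof}
Let $\psi^*$ be the primitive character inducing $\psi$. Its conductor $\mathfrak f$ divides $2q$. Let $\Delta$ be the discriminant of $K$. The function $L(s,\psi^*)$ is entire, and we write its nontrivial zeros as $\frac12+i\gamma$ with $\gamma$ real. Weil's explicit formula (\cite{We}; see also \cite[\S5.5]{IK}) states that, for smooth compactly supported $f$,
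\begin{align*}
\sum_\gamma\hat f(\gamma)={}&f(0)\log\frac{|\Delta|N\mathfrak f}{4\pi^2}
+\frac1\pi\int_\R\hat f(u)\operatorname{Re}\frac{\Gamma'}{\Gamma}\Big(\frac{1+|k_\psi|}2+iu\Big)du\\
&-\sum_\fa\frac{\Lambda_K(\fa)}{N\fa^{1/2}}\Big(\psi^*(\fa)f(\log N\fa)+\overline{\psi^*(\fa)}f(-\log N\fa)\Big),
\end{align*}
where $\Lambda_K$ is the von Mangoldt function of $K$.

Let $V$ be one of $U,V_1,\dots,V_r$, and take $f(x)=L^{-1}V(x/L)e^{-itx}$. Then $\hat f(u)=\hat V(L(u-t))$. The first term on the right is $O(1)$, since $X$ is large in terms of $D$ and $Q$. The second is $O(\cL(t,\psi))$ by Stirling's formula. In the last sum, the prime ideals dividing $2DQ$ contribute $O(1)$. The inert primes and the higher prime powers contribute
\[
\ll\frac1L\sum_{p\le X^{3/2}}\frac{\log p}{p}\ll1 .
\]
With $V^-(x)=V(-x)$, we obtain
\begin{equation}\label{eq:explicit}
\sum_\gamma\hat V(L(\gamma-t))=-P_V(t,\psi)-\overline{P_{V^-}(t,\psi)}+O(\cL(t,\psi)).
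\end{equation}

For $V=V_j$ we have $P_{V^-}=0$. By \eqref{eq:U} and the decay of $\hat V_j$,
\[
|\hat V_j(x)|\ll\sum_{l\in\Z}\frac{\hat U(x-l)}{1+l^2}\qquad(x\in\R).
\]
As the $\gamma$ are real, we may insert this in \eqref{eq:explicit}. We then apply \eqref{eq:explicit} again, with $V=U$ and with $t+l/L$ in place of $t$. Since $\cL(t+l/L,\psi)\le\cL(t,\psi)+\log(1+|l|)$, this yields
\[
|P_{V_j}(t,\psi)|\ll\cL(t,\psi)+\sum_{l\in\Z}\frac{|P_U(t+l/L,\psi)|}{1+l^2}.
\]
The lemma follows on multiplying these bounds, and using H\"older's inequality and $y^r\le1+y^{2r}$.
\end{proof}

\subsection{Completion of the proof}
For $\theta\in(-\pi,\pi]$ we have the Fourier series
\[
\Phi(T\theta)=\frac1{2\pi T}\sum_{k\in\Z}\hat\Phi(-k/T)e^{ik\theta}.
\]
Summing over the units of $\cO_q$ and using orthogonality on $I/I_q$, we find for each integral ideal $\fa\in I$ that
\[
\sum_{\substack{z\in\cO_q\\ (z)=\fa}}\Phi(T\arg z)=\frac{u_q}{2\pi c_qT}\sum_{\psi\in\Psi_q}\hat\Phi(-k_\psi/T)\psi(\fa).
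\]
The weight $w$ is supported on $I$, and $n+h\sqrt{-D}$ lies in $\cO_q$ exactly when $q\mid h$. Hence
\begin{equation}\label{eq:expand}
\sum_{h\equiv0\bmod q}R(h)=\frac{u_q}{2\pi c_qT}\sum_{\psi\in\Psi_q}\hat\Phi(-k_\psi/T)\,\Sigma(\psi),
\qquad
\Sigma(\psi)=\sum_\fa w(\fa)\psi(\fa)\Phi\Big(\frac{N\fa}{X^2}\Big).
\end{equation}
By \eqref{eq:cnf}, the trivial character contributes $H\Sigma/(2\ell g(q)X)$, which is the main term.

Let $\tilde\Phi(s)=\int_0^\infty\Phi(y)y^{s-1}dy$. Mellin inversion gives
\[
\Sigma(\psi)=\frac1{2\pi}\int_\R\tilde\Phi(\tfrac12+it)X^{1+2it}A(t,\psi)^2\prod_{j=1}^rP_{V_j}(t,\psi)\,dt .
\]
Divide the nontrivial characters into sets $\Psi^{(m)}$ for $m\ge0$. The set $\Psi^{(0)}$ is defined by $|k_\psi|\le T$, and for $m\ge1$ the set $\Psi^{(m)}$ is defined by $2^{m-1}T<|k_\psi|\le2^mT$. On $\Psi^{(m)}$ we have
\[
\hat\Phi(-k_\psi/T)\ll2^{-2m},\qquad \cL(t,\psi)\ll(1+m)\log(3+|t|).
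\]
Lemma \ref{lem:zeros}, followed by Lemma \ref{lem:twist} with $Y=2^mT$ and $j\in\{0,r\}$, shows that
\[
\sum_{\psi\in\Psi^{(m)}}|A(t,\psi)|^2\prod_{j=1}^r|P_{V_j}(t,\psi)|\ll(1+m)^r\log^r(3+|t|)\,2^mc_qT\fA .
\]
Since $\tilde\Phi$ decays rapidly, the nontrivial characters contribute to \eqref{eq:expand} an amount
\[
\ll X\fA\sum_{m\ge0}\frac{(1+m)^r}{2^{m}}\int_\R|\tilde\Phi(\tfrac12+it)|\log^r(3+|t|)\,dt\ll X\fA .
\]
This proves Proposition \ref{prop:main}.

\section{Proof of Theorem \ref{thm:2}}\label{sec:almost}

We may assume that $\eps\le\min(1,\alpha_1,\dots,\alpha_r)$. Implied constants may now depend on $D$, $\eps$ and the $\alpha_j$. It is essential that they do not depend on $Q$, except where this is indicated.

Let $\mathcal N(h,X)$ be the number of integers $n\in[X/2,2X]$ such that
\[
n^2+Dh^2=mp_1\cdots p_r,\qquad m\le X^{\eps/2},\qquad X^{\alpha_j-\eps/2}\le p_j\le X^{\alpha_j+\eps/2}.
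\]
Call $h$ \emph{good} if $\mathcal N(h,X)\ge X(\log X)^{-0.395}$ for arbitrarily large $X$. Multiplying $n$ and $h$ by a fixed integer $u$ only replaces $m$ by $u^2m$. So every multiple $uh$ of a good $h$ satisfies the conclusion of Theorem \ref{thm:2}, with $x=2uX$. It remains to show that almost all integers have a good divisor.

\subsection{A positive proportion of good integers}

\begin{lem}\label{lem:good}
There is a constant $c>0$, independent of $Q$, such that for all $H$ sufficiently large in terms of $Q$,
\[
\#\{h\le3H:(h,Q)=1,\ h\text{ is good}\}\ge 3cH\,\frac{\phi(Q)}Q .
\]
\end{lem}

\begin{proof}
Take $\delta=\eps/(20r)$. Let $V_j$ be supported in $[\alpha_j-\eps/2,\alpha_j+\eps/2]$ and equal to $1$ on $[\alpha_j-\eps/4,\alpha_j+\eps/4]$. By \eqref{eq:A} we have $\fA\asymp\Pi L$.

We first bound $\Sigma$ from below. Keep only the terms $\fm_1\fm_2\fp_1\cdots\fp_r$ with $X^{\alpha_j-\delta}<N\fp_j\le X^{\alpha_j}$ for all $j<r$. On each of these ranges $\sum\lambda_{V_j}(\fp)/N\fp\sim\delta$. The number $Z=X^2/N(\fm_1\fm_2\fp_1\cdots\fp_{r-1})$ lies between $X^{\alpha_r-\eps/10}$ and $X^{\alpha_r+\eps/10}$, so \eqref{eq:PIT} applies to the sum over $\fp_r$. Hence $\Sigma\gg X^2\fA^2/L\gg\Pi^2X^2L$.

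We have $g(p)\ge2$ and $g(p)=p+O(1)$ for all $p$, so $\prod_{p\mid Q}(1-1/g(p))\gg\phi(Q)/Q$. By M\"obius inversion and Proposition \ref{prop:main},
\begin{equation}\label{eq:lower}
\sum_{(h,Q)=1}R(h)=\frac{H\Sigma}{2\ell X}\prod_{p\mid Q}\Big(1-\frac1{g(p)}\Big)+O(\tau(Q)\Pi XL)\gg\frac{\phi(Q)}Q H\,\Pi^2XL,
\end{equation}
provided that $H$ is large in terms of $Q$.

An ideal in the support of $w$ has the form $\fm\fp_1\cdots\fp_r$ with $N\fm\le M^2<X^{\eps/2}\le N\fp_j$. It determines $\fm$, and its weight is $O(\tau(\fm))$. Proposition \ref{prop:sieve} with $\kappa=1$ therefore gives
\begin{equation}\label{eq:upper}
R(h)\ll\rho(h)\,\Pi^2XL .
\end{equation}
For an absolute constant $C_1$ we have $\rho(h)^2\le\sum_{d\mid h}\mu^2(d)C_1^{\omega(d)}/d$. At most $3H\phi(Q)/(dQ)+Q$ multiples of $d$ up to $3H$ are prime to $Q$. Thus, for $H$ large in terms of $Q$,
\begin{equation}\label{eq:rho}
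\sum_{\substack{h\le3H\\ (h,Q)=1}}\rho(h)^2\ll\frac{\phi(Q)}QH+Q(\log 3H)^{C_1}\ll\frac{\phi(Q)}QH .
\end{equation}

Let $\mathcal H_X$ be the set of $h\le3H$ with $(h,Q)=1$ and $R(h)\ge c_1\Pi^2XL$. If $c_1$ is small enough, independently of $Q$, the remaining $h$ contribute at most half of the lower bound in \eqref{eq:lower}. By \eqref{eq:upper} we then have $\sum_{h\in\mathcal H_X}\rho(h)\gg H\phi(Q)/Q$. Cauchy's inequality and \eqref{eq:rho} give
\[
\#\mathcal H_X\gg H\phi(Q)/Q .
\]

Let $h\in\mathcal H_X$. By Proposition \ref{prop:sieve}, the terms of $R(h)$ with $\tau(\fm)>L^{1.39}$ contribute
\[
\ll\rho(h)XL^{2^\kappa-1-1.39(\kappa-1)}.
\]
Since $2\log2<1.39$, this is $o(XL)$ for a fixed $\kappa$ slightly larger than $1$. Each remaining term is $O(L^{1.39})$, and every nonzero term is counted by $\mathcal N(h,X)$. Hence $\mathcal N(h,X)\gg_Q XL^{-0.39}$.

With $Q$ and $H$ fixed, there are only finitely many possibilities for $\mathcal H_X$. One of them occurs for arbitrarily large $X$, and all of its elements are good.
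\end{proof}

\subsection{Sets of multiples}
For a set $\mathcal G$ of positive integers, let $\mathcal M(\mathcal G)$ be the set of their positive multiples. A theorem of Davenport and Erd\H os \cite{DE} states that the lower natural density of $\mathcal M(\mathcal G)$ is the supremum of the densities of $\mathcal M(\mathcal F)$ over the finite subsets $\mathcal F\subset\mathcal G$.

Let $\mathcal G_Q$ be the set of good integers prime to $Q$. By Lemma \ref{lem:good} it has lower density at least $c\,\phi(Q)/Q$. As $u$ runs over the integers composed of primes dividing $Q$, the sets $u\mathcal G_Q$ are disjoint, and $\sum 1/u=Q/\phi(Q)$. So $\mathcal M(\mathcal G_Q)$ has lower density at least $c$. By the theorem just quoted, there is a finite set $\mathcal F\subset\mathcal G_Q$ such that $\mathcal M(\mathcal F)$ has density at least $c/2$.

Choose such sets $\mathcal F_1,\mathcal F_2,\dots$ in turn, each time taking $Q$ to be the product of the primes that divide an element of an earlier set. Membership of the sets $\mathcal M(\mathcal F_j)$ is then decided by congruences to pairwise coprime moduli. By the Chinese Remainder Theorem, the integers lying in none of $\mathcal M(\mathcal F_1),\dots,\mathcal M(\mathcal F_J)$ have density at most $(1-c/2)^J$. Letting $J\to\infty$, we see that the integers with no good divisor have density zero. This proves Theorem \ref{thm:2}, and with it Theorem \ref{thm:1} (iii).

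\end{document}
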